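\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}^d\setminus\{0\}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Isolated singularities of positive solutions of\\ $k$-Hessian equations of Lane--Emden type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the isolated singularities, at the origin and at infinity, of positive admissible solutions of
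$$\sigma_k(-D^2u)=u^q,\qquad 2\le k<d/2,\qquad \frac{kd}{d-2k}<q\le\frac{k(d+2)}{d-2k}.$$
No symmetry, growth or energy condition is assumed. Below the critical exponent, every singular solution is asymptotic to an explicit power of $|x|$. At the critical exponent it is asymptotic to a single Fowler solution. Singular solutions in $\Rp$ are radial. These are the Hessian counterparts of the theorems of Gidas--Spruck and Caffarelli--Gidas--Spruck. The proof combines dilations and a three-spheres theorem with a momentum identity, which takes the place of the Kelvin transform.
\end{abstract}

\section{Introduction}

This paper is devoted to positive solutions of the fully nonlinear equation
\begin{equation}\label{eq}
\sigma_k(-D^2u)=u^q
\end{equation}
near an isolated singular point $\zeta\in\{0,\infty\}$, that is, in a punctured ball or in the exterior of a ball in $\R^d$. Here $\sigma_k(S)$ is the $k$-th elementary symmetric function of the eigenvalues of $S$, and $2\le k<d/2$. A $C^2$ function $u$ is \emph{admissible} if $-D^2u$ takes its values in the cone $\Gamma_k:=\{\sigma_1>0,\dots,\sigma_k>0\}$. A \emph{solution} is always classical, positive and admissible. We put
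$$\beta:=\frac{d-2k}{k},\quad \tau:=\frac{2k}{q-k},\quad q_0:=\frac{kd}{d-2k},\quad q_*:=\frac{k(d+2)}{d-2k},\quad q_\sharp:=\frac{k(d+1)}{d-1-2k},$$
with $q_\sharp=\infty$ if $d=2k+1$. Unless otherwise stated $q>q_0$, which means that $0<\tau<\beta$.

The radial solutions show what should be expected.

\begin{example}\label{ex}
If $\psi=\psi(r)$, $r=|x|$, and $\psi'<0$, then
\begin{equation}\label{rad}
\sigma_k(-D^2\psi)=c_k\,r^{1-d}\big(r^{d-k}|\psi'|^k\big)',\qquad c_k:=\tfrac1k\tbinom{d-1}{k-1},
\end{equation}
and $\psi$ is admissible exactly where this is positive. In particular,
\begin{equation}\label{power}
\sigma_k(-D^2r^{-\gamma})=kc_k\gamma^k(\beta-\gamma)\,r^{-k(\gamma+2)}.
\end{equation}
So $\Phi:=|x|^{-\beta}$ is the fundamental solution, and \eqref{eq} has the singular solution
$$\Lambda|x|^{-\tau},\qquad \Lambda^{q-k}:=kc_k\tau^k(\beta-\tau).$$
For a radial solution $U$, let $X:=r^\tau U$ and $Y:=(r^{\tau+1}|U'|)^k$. In the variable $\log r$,
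\begin{equation}\label{ode}
\dot X=\tau X-Y^{1/k},\qquad \dot Y=-k(\beta-\tau)Y+X^q/c_k .
\end{equation}
The only equilibrium in the open quadrant is $(\Lambda,(\tau\Lambda)^k)$. Let $\varsigma:=(k+1)\tau-(d-2k)$, so that $q=q_*$ means $\varsigma=0$, and $q<q_\sharp$ means $\varsigma>-1$. The function
$$E:=\frac{k\,Y^{1+1/k}}{k+1}+\frac{X^{q+1}}{c_k(q+1)}-\tau XY+\frac{\varsigma\tau^kX^{k+1}}{k+1}$$
satisfies
\begin{equation}\label{lyap}
\dot E=\varsigma\,(\tau X-Y^{1/k})\big((\tau X)^k-Y\big).
\end{equation}
If $q=q_*$, then $E$ is conserved, and the equilibrium is its only critical point in the open quadrant. It is a nondegenerate global minimum, surrounded by periodic orbits. The solutions $r^{-\tau}X(\log r)$ with $X$ positive and periodic (possibly constant) are called \emph{Fowler solutions}.
\end{example}

Equation \eqref{eq} reads $\sigma_k(-D^2u)=Vu^k$ with the potential $V=u^{q-k}$. This suggests the following terminology, modelled on \cite{FP}.

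\begin{definition}
A solution $u$ is \emph{Fuchsian} at $\zeta$ if $|x|^{2k}u^{q-k}$ is bounded near $\zeta$, that is, if $u\le C|x|^{-\tau}$ there. It is \emph{regular} at $0$ (respectively, at $\infty$) if $u$ (respectively, $|x|^\beta u$) has a finite positive limit at that point.
\end{definition}

For $k=1$, the singularities were classified by Gidas and Spruck \cite{GS} when $q_0<q<q_*$, and by Caffarelli, Gidas and Spruck \cite{CGS} when $q=q_*$ (see also \cite{KMPS}). Bidaut-V\'eron and V\'eron \cite{BVV} treated Fuchsian solutions with $q_*<q<q_\sharp$. Han, Li and Teixeira \cite{HLT} extended \cite{CGS} to the $\sigma_k$-Yamabe equation, which is conformally invariant. The corresponding results for the $p$-Laplacian are very recent: see Yang \cite{Y} for the critical exponent, and Xu and Yang \cite{XY} and Esposito, Muglia, Sciunzi and Vuono \cite{EMSV} for the subcritical range.

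For $k\ge2$, the exponent $q_*$ was identified by Tso \cite{T}, and radial solutions were studied in \cite{CMM}. Labutin \cite{L} obtained Wolff potential estimates for $\sigma_k$. Phuc and Verbitsky \cite{PV} used them to characterize solvability and removable sets for \eqref{eq} in the sense of Hessian measures. These results do not give the pointwise behavior of a nonradial solution, and to our knowledge this question has remained open for every $k\ge2$. There are three obstacles. The equation has no Kelvin transform, it is not uniformly elliptic, and for $k\ge3$ it has no purely interior $C^2$ estimate.

Our first result is the sharp upper bound.

\begin{theorem}\label{thm:upper}
If $q_0<q\le q_*$, then every solution of \eqref{eq} near $\zeta$ is Fuchsian at $\zeta$.
\end{theorem}

The main result is the classification.

\begin{theorem}\label{thm:main}
Let $u$ be a solution of \eqref{eq} near $\zeta\in\{0,\infty\}$ which is not regular at $\zeta$.
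\begin{enumerate}
\item If $q_0<q<q_*$, then $\lim_{x\to\zeta}|x|^\tau u(x)=\Lambda$.
\item If $q=q_*$, then there is a Fowler solution $U$ such that
$$u(x)=U(|x|)\Big(1+O\big(\min\{|x|,|x|^{-1}\}^{1/4}\big)\Big)\qquad\text{as }x\to\zeta .$$
\item If $q_*<q<q_\sharp$ and $u$ is Fuchsian at $\zeta$, then $\lim_{x\to\zeta}|x|^\tau u(x)=\Lambda$.
\end{enumerate}
\end{theorem}

It follows that for $q_0<q\le q_*$ all solutions in $\Rp$ that are unbounded near $0$ are radial (Theorem~\ref{thm:global}).

\begin{remarks}
1. The strategy is that of Fraas and Pinchover \cite{FP} for the equation $-\Delta_pu+Vu^{p-1}=0$. A Fuchsian bound gives a uniform Harnack inequality, dilations lead to a limiting equation in $\Rp$, and a three-spheres theorem and barriers of Wolff type transfer the information back to $u$. In \cite{FP} the Fuchsian bound is assumed and the potential disappears in the limit. Here the bound has to be proved, and the limiting equation may be \eqref{eq} itself.

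2. Theorem~\ref{thm:upper} rests on a gradient form of Schoen's Harnack inequality (Proposition~\ref{prop:schoen}). For the $p$-Laplacian, Harnack inequalities of this kind are due to Qin and Zhang \cite{QZ}, who use a Pohozaev identity on necks, and to Zhang \cite{Z}. We also recall a recent preprint of Dai, Fu, Gui and Qin on Liouville theorems for \emph{entire} solutions of \eqref{eq}, although we could not check this reference. We do not use it, and we claim no priority concerning entire solutions.

3. The limiting equation is handled in Theorem~\ref{thm:sym}. Its proof was suggested by Brock's local symmetry \cite{B} and by the balancing of forces in \cite{KKS}. We use no rearrangement. Instead we minimize $u$ over segments, an operation that preserves admissibility in the weak sense.
\end{remarks}

The paper is organized as follows. Section~\ref{sec:pre} contains the Harnack inequality and two regularity lemmas. Section~\ref{sec:lim} describes the limits of dilations in which the potential disappears. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Section~\ref{sec:three} gives the three-spheres theorem and the lower bound, and Section~\ref{sec:sym} the symmetry theorem. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:app} contains the global result and a conjecture.

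\section{Preliminaries}\label{sec:pre}

We write $m(r)=m_u(r)$ and $M(r)=M_u(r)$ for the minimum and the maximum of $u$ on $\partial B_r$, and $f\asymp g$ if $f/g$ lies between two positive constants. Repeated indices are summed. Rescaling leads to the equations
\begin{equation}\label{eqmu}
\sigma_k(-D^2u)=\mu u^q,\qquad\mu>0 .
\end{equation}
Indeed, if $u$ solves \eqref{eq}, then $u(r\,\cdot)/N$ solves \eqref{eqmu} with $\mu=(r^\tau N)^{q-k}$.

The following facts can be found in \cite{CNS,W}. The cone $\Gamma_k$ is convex and stable under the addition of nonnegative matrices. The function $\sigma_k^{1/k}$ is concave, hence superadditive, on $\overline{\Gamma_k}$. The matrix $F=F(S):=(\sigma_k^{ij}(S))$, where $\sigma_k^{ij}:=\partial\sigma_k/\partial S_{ij}$, is positive definite on $\Gamma_k$. Its largest eigenvalue $\|F\|$ corresponds to the least eigenvalue of $S$, and $\|F\|\ge c\,\sigma_k^{1-1/k}$. The rows of $F(-D^2u)$ are divergence free.

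By ellipticity, solutions of \eqref{eqmu} are smooth, and real analytic \cite{M}. We also have the \emph{comparison principle}: if $\psi$ is admissible and $\sigma_k(-D^2\psi)>\sigma_k(-D^2u)$, then $u-\psi$ has no interior local maximum.

Let $b:=\beta+1=(d-k)/k$ and $\Phi_y:=\Phi(\cdot-y)$. The matrix $-D^2\Phi$ is a positive multiple of $\mathrm{diag}(-b,1,\dots,1)$. It lies on $\partial\Gamma_k$ and has $\sigma_j>0$ for $j<k$. The operator $F^{ij}(-D^2\Phi)\partial_{ij}$ is a positive multiple of the uniformly elliptic operator
$$L:=\partial_r^2+\frac br\,\partial_r+\frac{b}{(d-1)r^2}\,\Delta_{\mathbb S^{d-1}} .$$
We denote by $L_y$ its translate with center $y$. Clearly $L_y\Phi_y=0$. Since $\sigma_k(-D^2\Phi_y+tS)\ge0$ for $S\in\overline{\Gamma_k}$ and $t\ge0$, we have $L_yu\le0$ whenever $-D^2u\in\overline{\Gamma_k}$. This has two consequences.
\begin{itemize}
\item[(H)] For admissible $u$, $m_u(r)$ is a concave function of $r^{-\beta}$.
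\item[(S)] Let $h$ be continuous with values in $(0,\infty]$ in a domain not containing $y$. Suppose that, near each point where it is finite, $h$ is a uniform limit of admissible functions. If $h\ge c_0+c_1\Phi_y$ with equality at one point, then equality holds everywhere.
\end{itemize}
Statement (S) is the strong minimum principle for viscosity supersolutions of $L_y$.

For a solution of \eqref{eqmu} let $J:=(x-y)\cdot\nabla u+\beta u$ and $F=F(-D^2u)$. The \emph{Pohozaev integral} with center $y$ is
$$\PP_u(r):=\int_{\partial B_r(y)}\Big(F(u\nabla J-J\nabla u)\cdot\nu+\frac{q-k}{q+1}\,\mu r u^{q+1}\Big).$$
The center is $0$ unless another one is specified. From $-F^{ij}u_{ij}=k\sigma_k$ and $-F^{ij}J_{ij}=(x-y)\cdot\nabla\sigma_k+d\sigma_k$ we obtain
\begin{equation}\label{poh}
\PP_u'(r)=\frac{(d-2k)(q-q_*)}{q+1}\,\mu\int_{\partial B_r(y)}u^{q+1}.
\end{equation}

\begin{lemma}\label{lem:alg}
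Let $\lambda=(\lambda_1,\lambda')\in\Gamma_k$, $H:=\sigma_k(\lambda)$, $F^i:=\partial\sigma_k/\partial\lambda_i$, $a:=F^1=\sigma_{k-1}(\lambda')$, and $\varrho:=H/a-\lambda_1$. Then
\begin{equation}\label{alg}
\sum_{i\ge2}F^i\lambda_i^2\ge H\big(\sigma_1(\lambda')-k\varrho\big)+\frac{a\varrho^2}{b}\ge\frac{a\varrho^2}{b}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma_j'=\sigma_j(\lambda')$, so that $\sigma_k'=a\varrho$. The identity
$\sum_{i\ge2}\lambda_i^2\,\partial\sigma'_j/\partial\lambda_i=\sigma_1'\sigma_j'-(j+1)\sigma'_{j+1}$
shows that the left side of \eqref{alg} equals $\sigma_1'H-k\lambda_1a\varrho-(k+1)\sigma'_{k+1}$. Newton's inequality in $d-1$ variables reads $(k+1)\sigma'_{k+1}\le(k-1/b)a\varrho^2$. This gives the first inequality. Since $\lambda'\in\Gamma_{k-1}$, the same identity with $j=k-1$ gives $\sigma_1'\ge k\varrho$.
\end{proof}

With a solution of \eqref{eqmu} we associate
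$$g:=u^{-1/\beta},\qquad s:=|\nabla g|^2,\qquad A:=gD^2g-b\,\nabla g\otimes\nabla g=-\beta^{-1}g^{\beta+2}D^2u\in\Gamma_k .$$
The equation becomes
\begin{equation}\label{eqg}
\sigma_k(A)=H:=\mu\beta^{-k}g^{-\theta},\qquad \theta:=\beta q-d .
\end{equation}
The range $q_0<q\le q_*$ corresponds to $0<\theta\le2$.

Where $s>0$, put $e:=\nabla g/\sqrt s$, $\xi:=g\,D^2g\,e=g\nabla s/(2\sqrt s)$, $F=F(A)$ and $a:=F(e,e)$. Using $F^{ij}A_{ij}=kH$, and differentiating \eqref{eqg} along $\nabla g$, we find
\begin{align}
gF^{ij}g_{ij}&=kH+bsa,\label{B1}\\
\tfrac12g^2F^{ij}s_{ij}&=\tr\big(F(gD^2g)^2\big)+2bsF(\xi,e)-bs^2a-(\theta+k)Hs.\label{B2}
\end{align}

The next lemma is a logarithmic version of the interior gradient estimate of \cite{CW}.

\begin{lemma}\label{lem:grad}
Let $q$ be any real number, and let $u$ solve \eqref{eqmu} in $B_{2R}$. Then
$$|\nabla\log u|^2\le C(d,k,q)\Big(R^{-2}+\sup_{B_{2R}}(\mu u^{q-k})^{1/k}\Big)\qquad\text{in }B_R .$$
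\end{lemma}

\begin{proof}
We may assume that $R=1$ and that $u$ is a solution near $\overline{B_2}$. Let $\eta:=4-|x|^2$, and consider a positive maximum of $\eta^2s/g^2$. We may suppose that $\eps:=g/(\eta\sqrt s)$ is small at this point, since otherwise there is nothing to prove. The first order condition gives $\xi=s(e+O(\eps))$. The second order condition for the logarithm gives
$$0\ge\tfrac12g^2F^{ij}s_{ij}-2F(\xi,\xi)-s\,gF^{ij}g_{ij}+s^2a-C\eps^2s^2\|F\| .$$
Since $\tr(F(gD^2g)^2)=\tr(FA^2)+2bsF(\xi,e)-b^2s^2a$, identities \eqref{B1} and \eqref{B2} yield
$$0\ge\tr(FA^2)-\beta^2s^2a-C\eps s^2\|F\|-CHs .$$
The least eigenvalue of $A$ satisfies $\lambda_1\le A(e,e)\le-(\beta-C\eps)s<0$. By \eqref{alg}, $\tr(FA^2)\ge(1+1/b)\|F\|\lambda_1^2$. As $a\le\|F\|$, for small $\eps$ we get
$$s\le CH/\|F\|\le CH^{1/k}=C\beta^{-1}g^2(\mu u^{q-k})^{1/k}.\qedhere$$
\end{proof}

In particular, a Fuchsian solution satisfies the \emph{uniform Harnack inequality}
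\begin{equation}\label{harnack}
|\nabla\log u|\le C/|x|,\qquad M(r)\le Cm(r)\qquad\text{near }\zeta .
\end{equation}

We use three known regularity results.
\begin{itemize}
\item \cite{CNS}: In a ball, the Dirichlet problem for $\sigma_k(-D^2w)=\eps>0$ with smooth boundary values has an admissible solution which is smooth up to the boundary.
\item \cite[Theorem 1.5]{CW}: Let $u,w$ be smooth and admissible in a bounded domain, with $u>w$ inside and $u=w$ on the boundary. If $\sigma_k(-D^2u)=f(u)$, then $(u-w)^4|D^2u|\le C$. The constant is controlled by $d$, $k$, the $C^1$ norms of $u$ and $w$, the $C^{1,1}$ norm of $f$, and a positive lower bound for $f$.
\item \cite[Theorem 1.1]{S}: Let $\mathcal G(D^2z,z,x)$ be elliptic, with $\mathcal G(0,0,x)=0$. Suppose that it is uniformly elliptic and $C^2$ for $\|D^2z\|,|z|\le\delta$. Then a solution in $B_1$ with sufficiently small supremum norm satisfies $\|z\|_{C^{2,\alpha}(B_{1/2})}\le\delta$. The required smallness depends only on $d$, $\delta$, the ellipticity constants and the $C^2$ bound of $\mathcal G$.
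\end{itemize}

\begin{lemma}\label{lem:reg}
Let $u_j$ solve \eqref{eqmu} with $\mu_j\to\mu>0$, and let $u_j\to U>0$ locally uniformly in $D$. Assume that $D=\R^d$, or that $D=\Rp$ and $U\le C|x|^{-\tau}$. Then $u_j\to U$ in $C^\infty_{\rm loc}(D)$, and $U$ is a solution.
\end{lemma}

\begin{proof}
Fix $x_0\in D$. It suffices to find an open set $D'\Subset D$ containing $x_0$, and a smooth admissible function $w$ on $\overline{D'}$, with $w(x_0)<U(x_0)$ and $w>U$ on $\partial D'$. Indeed, Lemma~\ref{lem:grad} and the estimate of \cite{CW} on $\{u_j>w\}\cap D'$ then bound $D^2u_j$ near $x_0$, and the Evans--Krylov and Schauder estimates apply.

If $D=\Rp$, take $w=\eps(1+|x|^{-\gamma})$ with $\tau<\gamma<\beta$ and $\eps$ small, on a large annulus.

Let $D=\R^d$. Then $\inf U=0$, since otherwise comparison of $u_j$ with $c(R^2-|x|^2)$ gives $U(0)\ge cR^2$ for all $R$. Let $w$ solve $\sigma_k(-D^2w)=\eps$ in $D'=B_{2R}(x_0)$, with smooth boundary values strictly between $U$ and $U+\eta$. Then $w\ge\min_{\partial D'}U>0$. For small $\eps$, comparison with $u_j$ gives $w\le U+\eta$, and also $\eps w^{-k}\le R^{-2k}$. Lemma~\ref{lem:grad} with $q=0$ now gives
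$$w(x_0)\le C(d,k)\big(\inf\nolimits_{B_R(x_0)}U+\eta\big).$$
This is less than $U(x_0)$ if $R$ is large and $\eta$ is small.
\end{proof}

\begin{lemma}\label{lem:savin}
Let $\Psi=c_0+c_1\Phi_y$ with $c_0\ge0$ and $c_1>0$, and let $D'\Subset D\Subset\R^d\setminus\{y\}$. For each $\eps>0$ there is $\delta>0$ with the following property. If $u$ solves \eqref{eqmu} in $D$, $\mu<\delta$ and $|u-\Psi|<\delta$, then $\|u-\Psi\|_{C^3(D')}<\eps$.
\end{lemma}

\begin{proof}
By \eqref{rad}, there are radial solutions $\Psi_\mu$ of \eqref{eqmu} that tend smoothly to $\Psi$ on $\overline D$ as $\mu\to0$. For $f\ge0$ put
$$\mathcal T(S,f):=\sup\{t: S-tI\in\overline{\Gamma_k},\ \sigma_k(S-tI)\ge f\}.$$
This function is nondecreasing in $S$. Near $(-D^2\Psi(x),0)$ it agrees with the smooth implicit solution $t$ of $\sigma_k(S-tI)=f$, whose gradient in $S$ is $F/\tr F>0$. The difference $z=u-\Psi_\mu$ solves
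$$-\mathcal T\big(-D^2\Psi_\mu-D^2z,\ \mu(\Psi_\mu+z)^q\big)=0 .$$
So \cite{S} applies on small balls, uniformly in $\mu$. Schauder estimates and interpolation finish the proof.
\end{proof}

\section{The limiting dilated equation}\label{sec:lim}

In this section we describe the limits of solutions of \eqref{eqmu} as $\mu\to0$. The first lemma is a form of B\^ocher's theorem (cf.\ \cite{L}).

\begin{lemma}\label{lem:bocher}
Let $u_j$ solve \eqref{eqmu} with $\mu_j\to0$, and let $u_j\to h$ locally uniformly in $\Rp$, where $0<h<\infty$. Then $h=c_0+c_1\Phi$ with $c_0,c_1\ge0$.
\end{lemma}

\begin{proof}
By (H), the limits $c_0:=\lim_{r\to\infty}m_h(r)$ and $c_1:=\lim_{r\to0}r^\beta m_h(r)$ exist and are finite, and $h\ge c_0+c_1\Phi$. By Lemma~\ref{lem:grad}, $|\nabla\log h|\le C/|x|$. Hence $h(\rho\,\cdot)$ as $\rho\to\infty$, and $\rho^\beta h(\rho\,\cdot)$ as $\rho\to0$, are precompact. Their limits touch $c_0$ and $c_1\Phi$, respectively, from above, and by (S) they coincide with these functions.

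Thus $h<c_0+\eps+(c_1+\eps)\Phi$ near $0$ and near $\infty$. On a large annulus $R^{-1}<|x|<R$, compare $u_j$ with $c_0+\eps+(c_1+\eps)\Phi+\eta(R^2-|x|^2)$. Letting $j\to\infty$, $\eta\to0$, $R\to\infty$ and $\eps\to0$, we get $h\le c_0+c_1\Phi$.
\end{proof}

\begin{corollary}\label{cor:neck}
Let $u$ solve \eqref{eq} near $\zeta$, and let $r_j\to\zeta$ and $r_j^\tau N_j\to0$. Suppose that $u(r_j\,\cdot)/N_j\to h$ as in Lemma~\ref{lem:bocher}, and that $\inf_{\rho>0}\rho^\tau M_h(\rho)>0$. Then for large $j$
$$\PP_u(r_j)\asymp(r_j^\tau N_j)^{k+1}r_j^{-\varsigma}>0 .$$
In particular, $q\ne q_*$.
\end{corollary}

\begin{proof}
Since $0<\tau<\beta$, both $c_0$ and $c_1$ are positive. By Lemma~\ref{lem:savin} the convergence holds in $C^2$ near $\partial B_1$. For $h$ we have $J=\beta c_0$. Therefore
$$\frac{\PP_u(r_j)}{N_j^{k+1}r_j^{d-2k}}\longrightarrow-\beta c_0\int_{\partial B_1}F\nabla h\cdot\nu>0 .$$
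If $q=q_*$, then $\varsigma=0$ and $\PP_u$ is constant. This constant cannot be positive and tend to $0$.
\end{proof}

A pole that forms at a point where the equation holds is much more rigid.

\begin{lemma}\label{lem:pole}
Let $q\le q_*$, and let $D$ be $\R^d$ or $\Rp$. Let $u_j$ solve \eqref{eqmu}, with $\mu_j\to0$, in open sets exhausting $D$. Assume that the functions $g_j=u_j^{-1/\beta}$ are equi-Lipschitz on compact sets and converge locally uniformly to $g\not\equiv0$. If $g(y)=0$ for some $y\in D$, then $q=q_*$ and $g=c|x-y|$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $h:=g^{-\beta}$, and $n(\rho):=\rho^\beta\min_{\partial B_\rho(y)}h$ for small $\rho$. Let $0<N<n(\rho)$. For large $j$, the minimum principle for $L_y$ gives
$$u_j+\eps\Phi\ge N(\Phi_y-R^{-\beta})\qquad\text{in }B_R(y)\setminus B_\rho(y).$$
Here we take $\eps=0$ if $D=\R^d$. Otherwise we take $\eps>0$ and remove a small ball about $0$, on whose boundary $\eps\Phi$ exceeds the right side. In the limit, $h\ge n(\rho)\Phi_y$ in $D\setminus B_\rho(y)$.

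So $n$ is finite and nondecreasing for small $\rho$. Its limit $c_1$ at $0$ is positive, because $g$ is Lipschitz. Moreover, $z:=h-c_1\Phi_y\ge0$.

The functions $g(y+\rho\,\cdot)/\rho$ are precompact as $\rho\to0$. Each limit $g_0$ satisfies $g_0^{-\beta}\ge c_1\Phi$, with equality somewhere on $\partial B_1$. By (S), $h_\rho:=\rho^\beta h(y+\rho\,\cdot)\to c_1\Phi$ locally uniformly in $\Rp$.

\emph{Step 2.} Apply Lemma~\ref{lem:savin} to $\rho^\beta u_j(y+\rho\,\cdot)$, with $\rho$ small and fixed and $j$ large. It follows that $h$ is $C^{2,1}_{\rm loc}$ in a punctured neighborhood of $y$, that $u_j\to h$ in $C^2_{\rm loc}$ there, and that $h_\rho\to c_1\Phi$ in $C^{2,1}_{\rm loc}$.

Consequently, for $0\le\eps\le1$, the function $z-\eps\Phi_y$ solves a linear elliptic equation without lower order terms in a fixed punctured ball. The coefficients are the averages of $F^{ij}$ along the segment from $-D^2h$ to $-(c_1+\eps)D^2\Phi_y$. For $\eps>0$ this function tends to $-\infty$ at $y$. Applying the maximum principle and letting $\eps\to0$, we see that $z$ is bounded near $y$.

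\emph{Step 3.} Suppose that $z\not\equiv0$. Then $z>0$ by (S), and the minimum principle for $z+\eps\Phi_y$ shows that $z\ge c>0$ near $y$. By Schauder estimates, $z(y+\rho\,\cdot)\to z_0$ in $C^2_{\rm loc}(\Rp)$ along a sequence $\rho\to0$, where $Lz_0=0$ and $c\le z_0\le C$. The spherical mean of $z_0$ is a bounded combination of $1$ and $\Phi$. So it is a constant $\bar z>0$.

Consider the Pohozaev integral of $h$ with center $y$ and $\mu=0$. Here $J=(x-y)\cdot\nabla z+\beta z$. Put $J_0:=x\cdot\nabla z_0+\beta z_0$, whose mean on every sphere is $\beta\bar z$. Let $F_r$ be the radial eigenvalue of $F(-c_1D^2\Phi)$ on $\partial B_1$. Since $k(\beta+2)=d$, the powers of $\rho$ cancel under rescaling, and along our sequence
$$\PP_h(\rho)\to c_1F_r\int_{\partial B_1}(\partial_rJ_0+\beta J_0)=c_1F_r|\partial B_1|\beta^2\bar z>0 .$$
But $u_j$ is a solution in the whole ball $B_\rho(y)$, so $\PP_h(\rho)=\lim\PP_{u_j}(\rho)\le0$ by \eqref{poh}. Hence $z\equiv0$, that is, $g=c|x-y|$.

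It follows that $\PP_{u_j}(\rho)\to0$. On the other hand,
$$k\mu_j\int_{B_\rho(y)}u_j^q=-\int_{\partial B_\rho(y)}F\nabla u_j\cdot\nu$$
has a positive limit, and $u_j\ge c>0$ in $B_\rho(y)$. By \eqref{poh}, this forces $q=q_*$.
\end{proof}

\section{The Fuchsian bound}\label{sec:upper}

Throughout this section $q_0<q\le q_*$. In the notation of \eqref{eqg}, let $\Pi=\Pi[g]$ be the unique number larger than $s$ such that
$$\tbinom dk\,\Pi^{k-1}(\Pi-s)=H .$$
Thus $s\le\Pi$ and $H\le\binom dk\Pi^k$. The substitution $g\mapsto g(x_0+\rho\,\cdot)/\rho$ preserves the values of $\Pi$, and $g\mapsto cg$ multiplies them by $c^2$. Both substitutions preserve \eqref{eqmu}, up to a change of $\mu$.

\begin{lemma}\label{lem:max}
If $\Pi$ has a local maximum at a point $x_0$ of a domain $D$, then $q=q_*$, $\Pi$ is constant, and $g^2=c+\Pi|x-y|^2$ in $D$ for some $c>0$ and $y\in\R^d$.
\end{lemma}

\begin{proof}
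Normalize $\Pi(x_0)=1$. Put $t:=\theta/2\in(0,1]$ and $\delta:=H/\binom dk$, which is a constant multiple of $g^{-2t}$. The hypothesis says that $Z:=s+\delta-1\le0$ near $x_0$, with equality at $x_0$.

\emph{Case 1: $s(x_0)=0$.} At $x_0$ the inequality $D^2Z\le0$ reads $A^2\le tA$. So $0\le A\le tI$, and $\sigma_k(A)=\binom dk$ forces $t=1$. Let $g_0:=g(x_0)$. Then $s\le1-g_0^2/g^2$ near $x_0$, so $g\ge g_0$ and $(g^2-g_0^2)^{1/2}$ is $1$-Lipschitz there. Hence $g^2\le\bar g^2:=g_0^2+|x-x_0|^2$.

The matrix associated with $\bar g$ is $\bar A=I-\frac dk\nabla\bar g\otimes\nabla\bar g\in\Gamma_k$, and $\sigma_k(\bar A)=\binom dk g_0^2/\bar g^2$. Thus $\bar g^{-\beta}$ solves the same equation as $u$, and touches $u$ from below at $x_0$. The strong maximum principle and analyticity give $g=\bar g$.

\emph{Case 2: $s(x_0)>0$.} By \eqref{B1} and \eqref{B2}, $Q:=\frac12g^2F^{ij}Z_{ij}$ is a smooth function of the $2$-jet of $g$. We estimate it at any admissible jet that satisfies \eqref{eqg} and has $s>0$, $Z=0$ and $\nabla Z=0$.

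At such a jet $\xi=t\delta e$. So $e$ is an eigenvector of $A$ with eigenvalue $\lambda_1=t\delta-bs$, and
$$Q=\sum_{i\ge2}F^i\lambda_i^2+a\big[t^2\delta^2+(b+2t+1)t\delta s-bs^2\big]-H\big[(2t+k)s+kt\delta\big].$$
The first inequality in \eqref{alg}, with $\varrho=H/a+bs-t\delta$, gives
\begin{multline}\label{Q}
Q\ge at\delta\Big[\frac{b+1}{b}\,t\delta+(b+2t-1)s\Big]\\
+H\Big[\sigma_1(\lambda')-\Big(k-\frac1b\Big)\frac Ha-(d-2+2t)s-\frac{2t\delta}{b}\Big].
\end{multline}
Let $a_0:=\binom{d-1}{k-1}$, so that $H=(b+1)a_0\delta$, and define $\kappa>0$ by $a=a_0\kappa^{k-1}$. By Maclaurin's inequalities, $\sigma_1(\lambda')\ge(d-1)\kappa$ and $\sigma_k(\lambda')\le ba_0\kappa^k$. Since $H=a\lambda_1+\sigma_k(\lambda')$ and $s=1-\delta$, we get
$$(b+1)\delta\le\kappa^{k-1}\big((b+t)\delta+b(\kappa-1)\big),$$
and therefore $\kappa\ge1$. The right side of \eqref{Q} increases with $a$, so we may replace $a$ by $a_0$. This yields
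$$\frac QH\ge(d-1)(\kappa-1)+\frac{(1-t)^2}{b}\,\delta+\frac{(1-t)(b+1-2t)}{b+1}\,s\ge0 .$$
If $Q=0$, then $t=\kappa=1$ and $\sigma_k(\lambda')=ba_0$. The equality case of Maclaurin's inequality then gives $\lambda'=(1,\dots,1)$, and hence $D^2(g^2/2)=I$.

At $x_0$ we have $Q\le0$, so $q=q_*$. The functions $Z$, $\nabla Z$ and $\sigma_k(A)-H$ of the $2$-jet have independent differentials. To see this, vary in turn $\nabla g$, the vector $D^2g\,e$, and the restriction of $D^2g$ to $e^\perp$. Since $Q\ge0$ on their common zero set, we have $Q\ge-C(|Z|+|\nabla Z|)$ near $x_0$. By the strong maximum principle, $Z\equiv0$ near $x_0$. So $Q\equiv0$ and $D^2(g^2/2)=I$ there, and by analyticity $g^2=c+|x-y|^2$ in $D$. Finally, $c=g^2\delta>0$.
\end{proof}

\begin{proposition}\label{prop:schoen}
If $u$ solves \eqref{eqmu} near $\overline{B_R(x_0)}$, then
$$\Pi(x_0)\le C(d,k,q)\,R^{-2}\sup_{B_R(x_0)}g^2 .$$
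\end{proposition}

\begin{proof}
Otherwise, after scaling, there are solutions with $g_j\le1$ on $\overline{B_1}$ and $\Pi_j(0)\to\infty$. Let $x_j$ maximize $(1-|x|)^2\Pi_j$, and replace $g_j$ by $g_j(x_j+\Pi_j(x_j)^{-1/2}\,\cdot)$. The new functions are defined on balls exhausting $\R^d$, and
$$g_j\le1,\qquad\Pi_j(0)=1,\qquad\Pi_j\le1+o(1)\ \text{ on compact sets}.$$
Let $y_j$ maximize $2g_j(x)-|x|$ over the compact set $\{x\in\overline{B_{10}}:\Pi_j(x)\ge1\}$. This set contains $0$, so $|y_j|\le2$. Put
$$\rho_j:=g_j(y_j)\le1,\qquad G_j:=g_j(y_j+\rho_j\,\cdot)/\rho_j .$$
Then $G_j(0)=1$, $\Pi[G_j](0)\ge1$, and $\Pi[G_j]\le1+o(1)$ on compact sets. Along a subsequence, $G_j$ converges locally uniformly to a Lipschitz function $G$, and the corresponding constants $\mu_j$ converge to some $\mu\in[0,\infty)$.

Suppose that $\mu>0$. The bound on $H$ gives $\inf G>0$. By Lemma~\ref{lem:reg} the convergence is smooth, so $\Pi[G]$ attains its maximum $1$ at $0$. By Lemma~\ref{lem:max}, $G^2=c+|x-y|^2$.

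Suppose that $\mu=0$. Then $|\nabla G_j(0)|\to1$. If $G$ were positive everywhere, Lemma~\ref{lem:grad} on large balls would give $\nabla G_j(0)\to0$. So $G$ has a zero $y\ne0$, and $G=c|x-y|$ by Lemma~\ref{lem:pole}. By Lemma~\ref{lem:savin} the convergence is $C^1$ near $0$, so $c=1$.

In both cases $G\ge|x-y|$, and $G(0)=1$ gives $G\ge|x|-1$. By Lemma~\ref{lem:max}, there is $x_j'\in\partial B_7$ with $\Pi[G_j](x_j')\ge1$. The point $y_j':=y_j+\rho_jx_j'$ lies in $\overline{B_9}$ and has $\Pi_j(y_j')\ge1$. However,
$$2g_j(y_j')-|y_j'|\ge(12-o(1))\rho_j-|y_j|-7\rho_j>2g_j(y_j)-|y_j|$$
for large $j$. This contradicts the choice of $y_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $v(r):=r^\tau m(r)$ and $g_r:=(u(r\,\cdot)/m(r))^{-1/\beta}$. The corresponding constant in \eqref{eqmu} is $v(r)^{q-k}$. By (H) and the positivity of $m$, the functions $g_r$ are locally uniformly bounded in $\Rp$ as $r\to\zeta$. By Proposition~\ref{prop:schoen} they are locally equi-Lipschitz, and
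\begin{equation}\label{vg}
v(r)^{q-k}g_r^{-\theta}\le C\qquad\text{on }\partial B_1 .
\end{equation}
As $\max_{\partial B_1}g_r=1$, the function $v$ is bounded near $\zeta$. It remains to show that $M/m$ is bounded.

If not, there are $r_j\to\zeta$ such that $g_{r_j}\to g\not\equiv0$, with $g(y)=0$ for some $y\in\partial B_1$. By \eqref{vg}, $v(r_j)\to0$. Lemma~\ref{lem:pole} gives $q=q_*$ and $g=|x-y|/2$. Thus, locally uniformly in $\rho>0$,
\begin{equation}\label{prof}
v(\rho r_j)/v(r_j)\to2^\beta\rho^\tau(1+\rho)^{-\beta}.
\end{equation}
The right side tends to $0$ both as $\rho\to0$ and as $\rho\to\infty$.

Fix $r_0$ near $\zeta$, and let $\rho_j$ minimize $v$ on the closed interval with endpoints $r_0$ and $r_j$. Then $v(\rho_j)\to0$, so $\rho_j\to\zeta$. By \eqref{prof}, $|\log(\rho_j/r_j)|\to\infty$. Therefore a subsequential limit $\tilde g$ of $g_{\rho_j}$ satisfies $|x|^\tau\tilde g^{-\beta}\ge1$ in $\Rp$. No function $c|x-y|$ with $c>0$ does so. By Lemma~\ref{lem:pole}, $\tilde g$ has no zeros in $\Rp$. Now Corollary~\ref{cor:neck} gives $q\ne q_*$, a contradiction.
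\end{proof}

\section{Three-spheres theorem and small solutions}\label{sec:three}

In this section $q>q_0$ is arbitrary, and $v(r):=r^\tau M(r)$.

\begin{theorem}\label{thm:three}
Let $0<\gamma_1<\tau<\gamma_2<\beta$. There is $\delta_0>0$ with the following property. If $u$ solves \eqref{eq} near $\{r_1\le|x|\le r_2\}$ and $v\le\delta_0$ on $[r_1,r_2]$, then
\begin{equation}\label{three}
v(r)\le v(r_1)\Big(\frac{r_1}{r}\Big)^{\gamma_2-\tau}+v(r_2)\Big(\frac r{r_2}\Big)^{\tau-\gamma_1},\qquad r_1\le r\le r_2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\psi:=M(r_1)(r_1/r)^{\gamma_2}+M(r_2)(r_2/r)^{\gamma_1}$. By \eqref{power} and superadditivity, $\sigma_k^{1/k}(-D^2\psi)\ge c\,\psi/r^2$, where $c=c(d,k,\gamma_1,\gamma_2)>0$. At an interior maximum of $u/\psi$ we would have $u^{q/k}\ge c\,u/r^2$, that is, $(r^\tau u)^{2/\tau}\ge c$. This is impossible for small $\delta_0$. Hence $u\le\psi$.
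\end{proof}

\begin{lemma}\label{lem:small}
If $v(r)\to0$ as $r\to\zeta$, then $u$ is regular at $\zeta$. If $\zeta=\infty$, then moreover $|\nabla u|+|x||D^2u|\le C|x|^{-\beta-1}$ near $\infty$.
\end{lemma}

\begin{proof}
Let $\zeta=0$. Take $\gamma_1=k/q$ and let $r_1\to0$ in \eqref{three}. This gives $u^q\le C|x|^{-k}$. For large $K$, comparison with $K(2-|x|)+\eps\Phi$ in a small punctured ball, followed by $\eps\to0$, shows that $u$ is bounded. By (H), $m(r)$ increases to a limit $\ell\in(0,\infty)$ as $r\downarrow0$. By \eqref{harnack} and Lemma~\ref{lem:bocher}, $u(r\,\cdot)\to\ell$ locally uniformly.

Let $\zeta=\infty$. As $q\beta>d$, we can choose $\gamma_2$ with $\eta:=q\gamma_2-d>0$. Letting $r_2\to\infty$ in \eqref{three} gives $u^q\le C|x|^{-d-\eta}$. By \eqref{rad}, the Wolff type potential
$$\psi(r):=K\int_r^\infty(2-t^{-\eta})^{1/k}\,t^{-\beta-1}\,dt\qquad(r>1)$$
satisfies $\sigma_k(-D^2\psi)=c_kK^k\eta\,r^{-d-\eta}$. So $u\le\psi\le C\Phi$ near $\infty$ for large $K$. By (H), $r^\beta m(r)$ increases to a limit $\ell\in(0,\infty)$. By \eqref{harnack} and Lemmas~\ref{lem:bocher} and \ref{lem:savin}, $r^\beta u(r\,\cdot)\to\ell\Phi$ in $C^2_{\rm loc}$.
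\end{proof}

\begin{proposition}\label{prop:dich}
If $u$ is Fuchsian and not regular at $\zeta$, then $u\asymp|x|^{-\tau}$ near $\zeta$.
\end{proposition}

\begin{proof}
By \eqref{harnack} and Lemma~\ref{lem:small}, we need only exclude $\liminf v=0<\limsup v$. Suppose that this happens. Put $\tau_*:=(d-2k)/(k+1)<\beta$, and choose
$$0<\gamma_1<\min\{\tau,\tau_*\},\qquad\max\{\tau,\tau_*\}<\gamma_2<\beta,\qquad0<\delta<\min\{\delta_0,\limsup v\}.$$
There are disjoint intervals $(r_j^-,r_j^+)$ tending to $\zeta$, with $v<\delta$ inside and $v(r_j^\pm)=\delta$, on which the minimum $v(r_j)$ tends to $0$. By \eqref{harnack}, $r_j/r_j^-\to\infty$ and $r_j^+/r_j\to\infty$. Along a subsequence, Corollary~\ref{cor:neck} applies with $N_j=M(r_j)$. So $q\ne q_*$, and
$$0<\PP_u(r_j)\le Cv(r_j)^{k+1}r_j^{-\varsigma}.$$

Apply \eqref{three} on $[r_j,r_j^+]$ at $r=2r_j$, and on $[r_j^-,r_j]$ at $r=r_j/2$. Since $v(r_j)$ is the minimum, we get
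$$v(r_j)\le C(r_j/r_j^+)^{\tau-\gamma_1},\qquad v(r_j)\le C(r_j^-/r_j)^{\gamma_2-\tau}.$$
As $\varsigma=(k+1)(\tau-\tau_*)$ and $\gamma_1<\tau_*<\gamma_2$, it follows that $\PP_u(r_j)=o\big((r_j^\pm)^{-\varsigma}\big)$ for both signs. On the other hand, by \eqref{harnack}, the integral of $u^{q+1}$ over the annulus between $r_j$ and $r_j^\pm$ is at least $c(r_j^\pm)^{-\varsigma}$.

Now use \eqref{poh}, with $j$ large. If $q<q_*$, then $\PP_u<0$ for $r\ge r_j^+$. If $q>q_*$, then $\PP_u<0$ for $r\le r_j^-$. Either conclusion contradicts $\PP_u(r_i)>0$ for a suitable pair of large indices $i,j$.
\end{proof}

\section{Radial symmetry}\label{sec:sym}

\begin{theorem}\label{thm:sym}
Let $u$ solve \eqref{eq} in $\Rp$, with $u(x)\to\infty$ as $x\to0$. Assume that
$$u\asymp|x|^{-\gamma},\qquad|\nabla u|+|x||D^2u|\le C|x|^{-\gamma-1}\qquad\text{for }|x|\ge1,$$
where $\gamma\ge\tau$ and $\alpha:=(k+1)\gamma+2k-d+1>0$. Then $u$ is radial.
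\end{theorem}

We need two lemmas. Write $x=(x_1,x')$, and let $S'$ be the matrix $S$ with its first row and column deleted.

\begin{lemma}\label{lem:T}
Let $w$ be smooth and $S=-D^2w$. The vector field
$$T^i(w):=\frac1{k+1}\Big(\frac1k\,\frac{\partial^2\sigma_{k+1}}{\partial S_{i1}\partial S_{jl}}\,w_jw_l-w_1F^{ij}w_j\Big)$$
satisfies $\operatorname{div}T(w)=w_1\sigma_k(S)$. On any hyperplane $x_1=\mathrm{const}$, and for $\eta\in C_0^\infty$,
\begin{multline}\label{slice}
\int\eta\,T^1(w)\,dx'=\int\eta\Big(\frac{\sigma_k^{ij}(S')w_iw_j}{k(k+1)}-\frac{w_1^2\,\sigma_{k-1}(S')}2\Big)dx'\\
+\int\frac{w_1^2\,\sigma_{k-1}^{ij}(S')\eta_iw_j}{2(k+1)}\,dx',
\end{multline}
where the sums in \eqref{slice} run over $i,j\ge2$.
\end{lemma}

\begin{proof}
Here $\sigma_{k+1}$ is the sum of the principal minors of order $k+1$, with the entries of $S$ regarded as independent. Its second derivative above is antisymmetric in $i,j$ and divergence free in $i$. Hence the first term in the parentheses has divergence
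$$\sigma_{k+1}^{j1}w_j=\sigma_kw_1-(SF\nabla w)_1 .$$
The second term, with its sign, has divergence $(SF\nabla w)_1+k\sigma_kw_1$. This proves the first claim.

For $i=1$, the first term is $\frac1k\sigma_k^{jl}(S')w_jw_l$. Also $F^{11}=\sigma_{k-1}(S')$, and $F^{1j}=\sigma_{k-1}^{ij}(S')w_{1i}$ for $j\ge2$. Writing $w_1w_{1i}=\partial_i(w_1^2/2)$ and integrating by parts gives \eqref{slice}.
\end{proof}

The point of \eqref{slice} is that it involves only the restrictions of $w$ and $w_1^2$ to the hyperplane.

\begin{lemma}\label{lem:minor}
Let $w$ be smooth on a ball $B\subset\R^n$ of radius $R$, with $|\nabla w|\le KR$ and $D^2w\le KI$. Then each minor of order $j$ of $D^2w$ has $L^1(B)$ norm at most $CK^jR^n$. If a sequence of such functions converges in $C^1$ to a smooth function, then the minors converge weakly as measures in $B$.
\end{lemma}

\begin{proof}
The map $x\mapsto2x-\nabla w/K$ has Jacobian matrix $N\ge I$. It is therefore injective, and $\int_B\det N\le CR^n$. All minors of $N$ are bounded by $\det N$, and $D^2w=K(2I-N)$. This proves the bound.

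A minor of order $j$ is a sum of derivatives of products of a first derivative of $w$ and a minor of order $j-1$. So the convergence follows by induction on $j$, using the $L^1$ bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Set $u(0)=\infty$. Fix $c>0$, put $u^c(x):=u(2c-x_1,x')$, and define
$$w(x):=\min_{|t|\le1}u\big(c+t(x_1-c),\,x'\big),\qquad x\in\R^d .$$

\emph{Step 1: properties of $w$.} We have $w\le u$ and $w\le u(c,x')$. The points where the minimum is attained therefore stay away from the origin. Hence $w$ is locally Lipschitz and locally semiconcave. If $|x|$ is large, these points have modulus at least $|x|/C$, because $u\asymp|x|^{-\gamma}$. So for large $|x|$
\begin{equation}\label{wdecay}
w\le C|x|^{-\gamma},\qquad|\nabla w|\le C|x|^{-\gamma-1},\qquad D^2w\le C|x|^{-\gamma-2}I .
\end{equation}

In the half-space $\{x_1>c\}$ we have $w_1\le0$. At each point of this half-space, $w$ is touched locally from above by a solution of \eqref{eq}. This solution is $u$ if the minimum is attained at $t=1$, it is $u^c$ if $t=-1$, and it is a translate of $u$ if $|t|<1$. By Alexandrov's theorem, in the half-space
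$$-D^2w=S\,dx+\Sigma,\qquad S\in\Gamma_k\ \text{ and }\ \sigma_k(S)\ge w^q\ \text{ a.e.},$$
where $\Sigma$ is a singular measure with values in the nonnegative matrices.

Let $w^\eps,S^\eps,\Sigma^\eps$ denote mollifications of radius $\eps$. In $\{x_1>c+\eps\}$ we have $w^\eps_1\le0$, $S^\eps\in\Gamma_k$, and
$$D_\eps:=\sigma_k(S^\eps+\Sigma^\eps)-\sigma_k(S^\eps)\ge0 .$$
By the concavity of $\sigma_k^{1/k}$, also $\sigma_k(S^\eps)\ge(w^\eps)^q-o(1)$ as $\eps\to0$, uniformly on bounded sets.

Where $w$ is differentiable, its gradient is that of the touching solution. Since $w_1\le0$, it follows that, locally uniformly in $x'$,
\begin{equation}\label{cauchy}
w^\eps(c+\eps,x')\to u(c,x'),\qquad\nabla w^\eps(c+\eps,x')\to\big(-|u_1|,\nabla_{x'}u\big)(c,x').
\end{equation}

\emph{Step 2: the momentum identity.} Put $\widetilde T(w):=T(w)-w^{q+1}e_1/(q+1)$. Let $\eta\ge0$ be a cutoff function supported in $B_{2R}$, equal to $1$ on $B_R$, with $|\nabla\eta|\le C/R$ and $R$ large. By Lemma~\ref{lem:T},
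\begin{multline}\label{mom}
\int_{x_1>c+\eps}\eta\,|w_1^\eps|\big(\sigma_k(-D^2w^\eps)-(w^\eps)^q\big)\\
=\int_{x_1=c+\eps}\eta\,\widetilde T^1(w^\eps)\,dx'+\int_{x_1>c+\eps}\nabla\eta\cdot\widetilde T(w^\eps).
\end{multline}
The field $T$ is quadratic in the gradient and linear in the minors of order $k-1$ of the Hessian. By \eqref{wdecay}, Lemma~\ref{lem:minor} and $\gamma\ge\tau$, the last integral is $O(R^{-\alpha})$, uniformly in $\eps$. By \eqref{slice}, \eqref{cauchy} and Lemma~\ref{lem:minor} in $\R^{d-1}$, the first integral on the right tends, as $\eps\to0$, to
$$\int_{x_1=c}\eta\,\widetilde T^1(u)\,dx'=-\int_{x_1>c}\nabla\eta\cdot\widetilde T(u)=O(R^{-\alpha}).$$
Here we used that $\operatorname{div}\widetilde T(u)=0$ in $\{x_1\ge c\}$, a set which does not contain the origin.

By Step 1, the left side of \eqref{mom} is at least $\int\eta|w_1^\eps|D_\eps-o(1)$. Let $\eps\to0$ and then $R\to\infty$. For every compact $K\subset\{x_1>c\}$ we obtain
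\begin{equation}\label{defect}
\int_K|w_1^\eps|\,D_\eps\to0\qquad\text{as }\eps\to0 .
\end{equation}

\emph{Step 3: chords.} Consider a segment $[x^-,x^+]$ with $x_1^-<x_1^+$, on a line that is parallel to $e_1$ and misses the origin. Call it a \emph{chord} if $u(x^-)=u(x^+)=:\ell$, if $u>\ell$ between the endpoints, and if $u_1(x^-)>0>u_1(x^+)$. Chords exist by Sard's theorem on a line, since $u\to0$ at infinity. By the implicit function theorem, each chord belongs to a smooth family of chords with endpoints $x_1^\pm(x',\ell)$.

Suppose that a chord has $c:=(x_1^-+x_1^+)/2>0$, and construct $w$ with this $c$. Near $x^+$ we have $w=\min\{u,u^c\}$. There $|w_1^\eps|$ is bounded away from $0$, and $S^\eps$ stays in a compact subset of $\Gamma_k$. The function $\sigma_k$ is monotone on $\Gamma_k$ and affine along matrices of rank one. Hence $D_\eps\ge c'\tr\Sigma^\eps$ near $x^+$, with $c'>0$.

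If $\nabla u(x^+)\ne\nabla u^c(x^+)$, then $\tr\Sigma$ is, near $x^+$, the surface measure of $\{u=u^c\}$ with the positive density $|\nabla(u-u^c)|$. This contradicts \eqref{defect}. So $\nabla u(x^+)=\nabla u^c(x^+)$.

Since $\partial_\ell x_1^\pm=1/u_1(x^\pm)$ and $\nabla_{x'}x_1^\pm=-(\nabla_{x'}u/u_1)(x^\pm)$, this equality says that $x_1^-+x_1^+$ has zero gradient. The same argument applies to all nearby chords, so $x_1^-+x_1^+$ is locally equal to $2c$. Hence $u=u^c$ on an open set, and by analyticity on $\R^d\setminus\{0,2ce_1\}$. This is impossible, because $u^c$ is bounded near $0$.

Reversing $e_1$ excludes $c<0$. So every chord has $c=0$, and by analyticity $u$ is even in $x_1$. The direction $e_1$ was arbitrary, so $u$ is radial.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In all three cases $u\asymp|x|^{-\tau}$ near $\zeta$, by Theorem~\ref{thm:upper} and Proposition~\ref{prop:dich}. By \eqref{harnack} and Lemma~\ref{lem:reg}, the dilations $r^\tau u(r\,\cdot)$ are precompact in $C^\infty_{\rm loc}(\Rp)$ as $r\to\zeta$. In particular $|D^ju|\le C_j|x|^{-\tau-j}$ near $\zeta$.

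Every limit $U$ of these dilations solves \eqref{eq} and satisfies the same bounds in all of $\Rp$. Theorem~\ref{thm:sym} applies with $\gamma=\tau$ and $\alpha=1+\varsigma>0$. So $U$ is radial, and $U'<0$ by admissibility. In \eqref{ode} we have $X\asymp1$ and $Y\le C$ on the whole line. Integrating the second equation from $-\infty$ gives $Y\asymp1$. Thus the orbit of $U$ lies in a fixed compact subset of the open quadrant.

\medskip\noindent\emph{Parts 1 and 3.} Here $\varsigma\ne0$, so $E$ is monotone along the orbit, by \eqref{lyap}. Both limit sets of the orbit are invariant subsets of $\{\dot X=0\}$, so they reduce to the equilibrium. Hence $E$ is constant on the orbit, and $X\equiv\Lambda$. Every limit of the dilations is therefore $\Lambda|x|^{-\tau}$, as claimed.

\medskip\noindent\emph{Part 2.} We use the linearized equation, as is done for $k=1$ in \cite{KMPS}. Write $T:=|\log r|$, so that $T\to\infty$ as $r\to\zeta$. The rotational derivatives $\psi_{ij}:=x_iu_j-x_ju_i$ have zero spherical means, and solve
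$$-\operatorname{div}(F\nabla\psi)=qu^{q-1}\psi .$$
The function $\omega(T):=r^\tau\max_{i,j}\max_{\partial B_r}|\psi_{ij}|$ is bounded for $T\ge T_0$. We claim that
\begin{equation}\label{rate}
\omega(T)\le Ce^{-T/2}.
\end{equation}

Assume that $\omega\not\equiv0$. Call $T$ \emph{good} if $\omega(T')\le e^{|T'-T|/2}\omega(T)$ for all $T'\ge T_0$. For each $T$, any maximum point of $T'\mapsto\omega(T')e^{-|T'-T|/2}$ is good. So \eqref{rate} follows if the set of good points is bounded.

Suppose that it is unbounded. Dilate along a sequence of good points, and divide a maximizing $\psi_{ij}$ by $\omega(T)$. By Schauder estimates we obtain a radial limit $U$ and a solution $\psi\not\equiv0$ of the equation linearized at $U$ in $\Rp$. It has zero spherical means, and
$$|\psi|\le r^{-\tau}\max\{r,1/r\}^{1/2}.$$

Expand $\psi$ in spherical harmonics. Write the coefficient of a harmonic with eigenvalue $\nu\ge d-1$ as $|U'|\varphi$. Translations show that $|U'|$ solves the corresponding ordinary differential equation for $\nu=d-1$. Therefore
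$$(p_1\varphi')'=(\nu-d+1)\,p_2\,\varphi,\qquad p_1:=r^{d-k}|U'|^{k+1}\asymp r^{-1},$$
with a positive function $p_2$. Also $|\varphi|\le C\max\{r^{1/2},r^{3/2}\}$. If $\varphi\not\equiv0$, then up to a change of sign there is a point where $\varphi>0$ and $\varphi'>0$, because $\varphi(0+)=0$. Beyond that point $p_1\varphi'$ is nondecreasing, so $\varphi\ge cr^2$ for large $r$. This contradicts the bound on $\varphi$. Hence $\psi\equiv0$, and \eqref{rate} is proved.

By Schauder estimates, \eqref{rate} also holds for the scaled derivatives of the $\psi_{ij}$. The spherical mean $\bar u$ of $u$ is an average of rotations of $u$. Hence
$$r^{\tau+j}|D^j(u-\bar u)|\le Ce^{-T/2},\qquad j=0,1,2 .$$
The pair $(X,Y)$ formed from $\bar u$ thus solves \eqref{ode} with an error $O(e^{-T/2})$. For large $T$ it stays in a compact subset of the open quadrant. So $E(X,Y)=E_\infty+O(e^{-T/2})$ for some constant $E_\infty$.

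If $E_\infty$ is the minimum of $E$, then $X=\Lambda+O(e^{-T/4})$, since the minimum is nondegenerate.

Otherwise, the limit set of $(X,Y)$ is a compact, connected, invariant subset of a regular level curve of $E$. It is therefore a periodic orbit. Near this orbit there are smooth coordinates $(E,\vartheta)$, $\vartheta\in\R/\mathbb Z$, in which \eqref{ode} reads $\dot E=0$, $\dot\vartheta=\Omega(E)$. For our trajectory, $\dot\vartheta=\Omega(E_\infty)+O(e^{-T/2})$. Hence
$$\vartheta=\Omega(E_\infty)\log r+\vartheta_\infty+O(e^{-T/2}).$$
So $X$ is within $O(e^{-T/2})$ of the first component of one periodic solution of \eqref{ode}. In both cases Part 2 follows.\qed

\section{An application and a conjecture}\label{sec:app}

The local classification at the two ends gives a global one.

\begin{theorem}\label{thm:global}
Let $u$ be a solution of \eqref{eq} in $\Rp$ which is unbounded near $0$. Assume that $q_0<q\le q_*$, or that $q_*<q<q_\sharp$ and $u\le C|x|^{-\tau}$. Then $u$ is radial. If $q=q_*$, then $u$ is a Fowler solution.
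\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, $u\asymp|x|^{-\tau}$ near $0$. If $u$ is regular at $\infty$, then Lemma~\ref{lem:small} shows that Theorem~\ref{thm:sym} applies with $\gamma=\beta$. If it is not, the bounds at the beginning of Section~\ref{sec:main} show that it applies with $\gamma=\tau$. So $u$ is radial.

Let $q=q_*$. The orbit of $u$ lies on a level set of $E$, and as $r\to0$ it approaches the orbit of a Fowler solution. The level set is either the equilibrium or a regular curve, so the two orbits coincide.
\end{proof}

The exponent $q_\sharp$ enters our argument only through the decay of the momentum flux in \eqref{mom}. It is also the exponent at which the equation linearized at $\Lambda|x|^{-\tau}$ acquires the nonradial solutions $x_i|x|^{-\tau-1}$, which have the same homogeneity as the solution itself.

For $q>q_*$ we have not proved the Fuchsian bound, since the sign conditions used in Lemmas~\ref{lem:pole} and \ref{lem:max} fail there. We expect it to persist.

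\begin{conjecture}
If $q_*<q<q_\sharp$, then every solution of \eqref{eq} in a punctured ball is Fuchsian at the origin.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{BVV} M.-F.~Bidaut-V\'eron, L.~V\'eron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, \emph{Invent. Math.} 106 (1991) 489--539.

\bibitem{B} F.~Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000) 157--204.

\bibitem{CGS} L.~Caffarelli, B.~Gidas, J.~Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989) 271--297.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg, J.~Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, \emph{Acta Math.} 155 (1985) 261--301.

\bibitem{CW} K.-S.~Chou, X.-J.~Wang, A variational theory of the Hessian equation, \emph{Comm. Pure Appl. Math.} 54 (2001) 1029--1064.

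\bibitem{CMM} Ph.~Cl\'ement, R.~Man\'asevich, E.~Mitidieri, Some existence and non-existence results for a homogeneous quasilinear problem, \emph{Asymptot. Anal.} 17 (1998) 13--29.

\bibitem{EMSV} F.~Esposito, L.~Muglia, B.~Sciunzi, D.~Vuono, Classification of singular solutions to the subcritical Lane--Emden equation in $\R^N\setminus\{0\}$, arXiv:2607.05128.

\bibitem{FP} M.~Fraas, Y.~Pinchover, Isolated singularities of positive solutions of $p$-Laplacian type equations in $\R^d$, \emph{J. Differential Equations} 254 (2013) 1097--1119, arXiv:1008.3873.

\bibitem{GS} B.~Gidas, J.~Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} 34 (1981) 525--598.

\bibitem{HLT} Z.-C.~Han, Y.~Y.~Li, E.~V.~Teixeira, Asymptotic behavior of solutions to the $\sigma_k$-Yamabe equation near isolated singularities, \emph{Invent. Math.} 182 (2010) 635--684.

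\bibitem{KKS} N.~Korevaar, R.~Kusner, B.~Solomon, The structure of complete embedded surfaces with constant mean curvature, \emph{J. Differential Geom.} 30 (1989) 465--503.

\bibitem{KMPS} N.~Korevaar, R.~Mazzeo, F.~Pacard, R.~Schoen, Refined asymptotics for constant scalar curvature metrics with isolated singularities, \emph{Invent. Math.} 135 (1999) 233--272.

\bibitem{L} D.~A.~Labutin, Potential estimates for a class of fully nonlinear elliptic equations, \emph{Duke Math. J.} 111 (2002) 1--49.

\bibitem{M} C.~B.~Morrey, On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations I, \emph{Amer. J. Math.} 80 (1958) 198--218.

\bibitem{PV} N.~C.~Phuc, I.~E.~Verbitsky, Quasilinear and Hessian equations of Lane--Emden type, \emph{Ann. of Math.} 168 (2008) 859--914.

\bibitem{QZ} G.~Qin, Y.~R.-Y.~Zhang, A Pohozaev-type neck proof of a conditional Harnack inequality in the critical $p$-Laplacian setting, arXiv:2606.05990.

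\bibitem{S} O.~Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007) 557--578.

\bibitem{T} K.~Tso, Remarks on critical exponents for Hessian operators, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990) 113--122.

\bibitem{W} X.-J.~Wang, The $k$-Hessian equation, in: \emph{Geometric Analysis and PDEs}, Lecture Notes in Math. 1977, Springer, 2009, pp.~177--252.

\bibitem{XY} M.~Xu, H.~Yang, Isolated singularities of weak solutions to the quasilinear Lane--Emden equation, arXiv:2611.30803.

\bibitem{Y} H.~Yang, Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities, arXiv:2611.09440.

\bibitem{Z} Y.~R.-Y.~Zhang, Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality, arXiv:2608.09113.

\end{thebibliography}
\end{document}
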